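\documentclass[12pt]{amsart}
\usepackage{amssymb,hyperref}
\newcommand\bR{\mathbb{R}}
\newcommand\bZ{\mathbb{Z}}
\newcommand\bP{\mathbb{P}}
\newcommand\cB{\mathcal{B}}
\DeclareMathOperator\Diff{Diff}
\DeclareMathOperator\Aut{Aut}
\DeclareMathOperator\Out{Out}
\DeclareMathOperator\Hom{Hom}
\DeclareMathOperator\GL{GL}
\DeclareMathOperator\SL{SL}
\DeclareMathOperator\SO{SO}
\DeclareMathOperator\SU{SU}
\DeclareMathOperator\Fl{Fl}
\DeclareMathOperator\Fr{Fr}
\DeclareMathOperator\VDim{VDim}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{que}[thm]{Question}
\numberwithin{equation}{section}

\begin{document}
\title[Virtual critical dimension]{Virtual critical dimension of automorphism groups of free groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that a compact connected $d$--manifold carries at most $5d/4$ pairwise commuting infinite Kazhdan groups of $C^1$ diffeomorphisms. No invariant measure is assumed. As a corollary, if $n\ge 5d+4$ then no finite index subgroup of $\Aut(F_n)$ or $\Out(F_n)$ has a faithful $C^1$ action on such a manifold. The least dimension in which $\Aut(F_n)$ virtually acts faithfully therefore grows linearly with $n$.
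\end{abstract}

\maketitle

\section{Introduction}

Throughout, $M$ is a compact connected smooth manifold of dimension $d\ge1$, possibly with boundary, and $\Diff^1(M)$ is its group of $C^1$ diffeomorphisms. We define the \emph{virtual critical dimension} of a group $G$ by
\[
\VDim(G)=\inf\{\dim M\mid \text{a finite index subgroup of $G$ embeds in }\Diff^1(M)\},
\]
where $\inf\varnothing=\infty$. For lattices of higher rank, this number is the subject of the Zimmer program. For example, $\VDim(\SL_n(\bZ))=n-1$ for $n\ge3$, by work of Brown--Damjanovi\'c--Zhang~\cite{BDZ} building on that of Brown--Fisher--Hurtado~\cite{BFH}.

\subsection{Main results}
Our goal is to find the order of growth of $\VDim(\Aut(F_n))$, where $F_n$ is the free group of rank $n$. We obtain it from a general restriction on direct products. By a \emph{Kazhdan group} we mean a discrete group with property~(T).

\begin{thm}\label{thm:main}
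Let $G_1,\ldots,G_k$ be Kazhdan groups. Under every homomorphism
\[G_1\times\cdots\times G_k\longrightarrow\Diff^1(M),\]
at most $d+\lfloor d/4\rfloor$ of the factors have infinite image.
\end{thm}

The bound has the right order of magnitude, since $\SL_3(\bZ)^k$ acts faithfully on $(S^2)^k$.

\begin{cor}\label{cor:aut}
Suppose that $n\ge 4(d+\lfloor d/4\rfloor+1)$, which holds whenever $n\ge5d+4$. Let $\Gamma$ be a finite index subgroup of $\Aut(F_n)$ or of $\Out(F_n)$. Then the kernel of every homomorphism $\Gamma\to\Diff^1(M)$ contains a finite index subgroup of a copy of $\Aut(F_4)$. Consequently, for all $n\ge2$ we have
\[
\frac{n-3}5\le\VDim(\Aut(F_n))\le 3n,\qquad \frac{n-3}5\le\VDim(\Out(F_n)).
\]
\end{cor}

Here is the deduction from Theorem~\ref{thm:main}. Put $k=\lfloor n/4\rfloor$ and write $F_n=A_1*\cdots*A_k*B$, with each $A_i$ of rank four. The product of the groups $\Aut(A_i)$ embeds in $\Aut(F_n)$. It also embeds in $\Out(F_n)$, since only the identity of $F_n$ normalizes both $A_1$ and $A_2$. By Nitsche's theorem~\cite{Nitsche}, the group $\Aut(F_4)$ has property~(T), and hence so does each $G_i=\Gamma\cap\Aut(A_i)$. As $k>d+\lfloor d/4\rfloor$, some $G_i$ has finite image. (Factors of rank five and the earlier theorem of Kaluba--Nowak--Ozawa~\cite{KNO} would also give a linear bound.) For the upper bound, let $\Aut(F_n)$ act on $\Hom(F_n,\SU(2))=(S^3)^n$. This analytic action is faithful, because an injective homomorphism $F_n\to\SU(2)$ exists and has trivial stabilizer.

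Whether the Zimmer program extends to these groups is a known problem; see Fisher's survey~\cite{Fisher}. Bridson and Vogtmann~\cite{BV} proved that for $n\ge3$, the index two subgroup of $\Aut(F_n)$ acts trivially on spheres of dimension less than $n-1$ and on contractible manifolds of dimension less than $n$. They also treated any fixed compact manifold, for $n$ large in terms of its dimension and Betti numbers. Ye~\cite{Ye} obtained a dimension bound under a hypothesis on the Euler characteristic. These results apply to homeomorphisms, but they rest on torsion, and Bridson and Vogtmann single out the case of finite index subgroups as unknown. The theorems on lattices do not help, because every homomorphism from an irreducible lattice of higher rank to $\Out(F_n)$ has finite image~\cite{BW}. To our knowledge, it was not known that $\VDim(\Aut(F_n))$ is unbounded, or even that it ever exceeds two.

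For $M=S^1$, Theorem~\ref{thm:main} goes back to Parwani~\cite{Parwani}. In higher dimensions, the closest results assume an invariant measure. Furman and Monod~\cite{FM} found dimension bounds for volume preserving actions of products of Kazhdan groups in which every factor is ergodic. Very recently, Lee and Miller~\cite{LM} proved that a $C^r$ action of a Kazhdan group on a closed manifold, with $r\ge10\lfloor d/4\rfloor+9$, is isometric if it preserves a probability measure and a measurable Riemannian metric. Theorem~\ref{thm:main} needs neither invariant object, and it holds in class $C^1$.

We also obtain a three-dimensional counterpart of Morita's non-lifting theorem for surfaces~\cite{Morita}. Let $W_n$ be the connected sum of $n$ copies of $S^1\times S^2$. Its mapping class group contains $\Out(F_n)$ with finite index~\cite{BBP}, so the case $d=3$ of Corollary~\ref{cor:aut} gives the following.

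\begin{cor}
If $n\ge16$, then no finite index subgroup of the mapping class group of $W_n$ is realized by $C^1$ diffeomorphisms.
\end{cor}

We do not expect the constant $1/5$ to be optimal, and we prove nothing about homeomorphisms or noncompact manifolds. Moreover, Corollary~\ref{cor:aut} produces a large kernel, but it does not show that the image is finite. For lattices that last step is supplied by the normal subgroup theorem, which fails for $\Aut(F_n)$.

\begin{que}
If $n$ is large in terms of $d$, does every $C^1$ action of a finite index subgroup of $\Aut(F_n)$ on a compact $d$--manifold have finite image?
\end{que}

\subsection{The dynamics behind the main result}
Our starting point is the argument of Kim, Koberda and Rivas~\cite{KKR} for a product $G_1\times G_2$ acting on the circle. A factor without an invariant measure contains an element with hyperbolic fixed points, and this leaves almost no room for the other factor. For large factors one therefore gets an invariant measure for the product, then a fixed point for a large subgroup, and finally a contradiction from the theory of the interval. Since only commutation is used, the conclusion passes to finite index subgroups.

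We follow the same plan, with Lyapunov functionals in place of hyperbolic fixed points. Each factor without an invariant measure uses up one functional, and there are only $d$ of them. Write $\Fl(M)$ for the bundle of complete flags in $TM$, and $\Fr(M)$ for the bundle of frames.

\begin{prop}\label{prop:flags}
Let $G_1,\ldots,G_k$ be finitely generated groups whose product acts by $C^1$ diffeomorphisms on a closed manifold $M$. Then there is a set $I\subseteq\{1,\ldots,k\}$ with $|I|\ge k-d$ such that $\prod_{i\in I}G_i$ preserves a Borel probability measure on $\Fl(M)$.
\end{prop}

This is sharp, as shown by $d$ non-elementary Fuchsian groups acting on $(S^1)^d$. The proof applies the invariance principle in a direction annihilated by all the Lyapunov functionals. For lattices this device is used in~\cite{BDZ}, where the choice of direction is credited to Hurtado. Here, independent random walks on the factors take the place of the Cartan subgroup.

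On the circle, the rotation number converts an invariant measure into a fixed point. Our substitute is the following.

\begin{prop}\label{prop:lie}
Let $H$ be a Kazhdan group acting by $C^1$ diffeomorphisms on a closed manifold $M$, and preserving a Borel probability measure on $\Fl(M)$. Then there are a finite index subgroup $H_0\le H$, a compact connected semisimple Lie group $K$ with at most $d/4$ simple factors, and a homomorphism $\iota\colon H_0\to K$ with dense image, such that $\ker\iota$ fixes a point of $\Fr(M)$.
\end{prop}

The group $K$ may be trivial. In high regularity, the theorem of Lee and Miller gives more than this. We give a separate $C^1$ argument, based on Zimmer's discrete spectrum theorem~\cite{Z91} and on the displacement estimates of Bochner--Montgomery~\cite{BM} and Thurston~\cite{Thurston}.

\section{Preliminaries}

Kazhdan groups are finitely generated, and their solvable quotients are finite. The class is closed under finite index subgroups and finite direct products. Every Kazhdan group $H$ has a finite subset $S$ and a constant $C$ such that
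\begin{equation}\label{eq:gap}
\|\xi-P\xi\|\le C\max_{s\in S}\|s\xi-\xi\|
\end{equation}
for each vector $\xi$ in each unitary representation, where $P$ is the orthogonal projection onto the invariant vectors. See~\cite{BHV} for these facts.

\begin{thm}[Zimmer]\label{thm:zimmer}
Let $H$ be a Kazhdan group.
\begin{enumerate}
\item Over an ergodic probability measure preserving action of $H$, every measurable cocycle into an amenable Lie group is cohomologous to a cocycle into a compact subgroup \textup{\cite[Theorem 9.1.1]{Zbook}}.
\item Every homomorphism $H\to\SO(3)$ has finite image \textup{\cite{Z84}}.
\end{enumerate}
\end{thm}

\begin{thm}[Thurston stability~\cite{Thurston}]\label{thm:thurston}
If a finitely generated group with finite abelianization acts on $M$ by $C^1$ diffeomorphisms and fixes a point of $\Fr(M)$, then it acts trivially.
\end{thm}

We recall why a boundary does no harm. The set of global fixed points with trivial derivative is closed. Suppose one of its points is a limit of points $x_j$ that are not globally fixed, and let $S$ be a finite generating set. In a chart modeled on $\bR^d$ or a half-space, a subsequence of the maps $h\mapsto(hx_j-x_j)/\max_{s\in S}|sx_j-x_j|$ converges to a nonzero homomorphism to $\bR^d$. This is impossible, so the set is also open.

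\begin{thm}[See Mackey~\cite{Mackey}]\label{thm:mackey}
Let a countable group $H$ act ergodically on a standard probability space $(X,\eta)$, preserving $\eta$. The closed span of the finite dimensional invariant subspaces of $L^2(\eta)$ is the $L^2$ space of a sub-$\sigma$--algebra. If this span is all of $L^2(\eta)$, then the action is isomorphic to the translation action on a homogeneous space of a compact metrizable group $K$, through a homomorphism $H\to K$ with dense image.
\end{thm}

We use the higher rank Oseledets theorem in the following form.

\begin{thm}[{\cite[Part I, Theorem 2.4]{BRHW}}]\label{thm:oseledets}
Let $A$ be a measurable $\GL_d(\bR)$--valued cocycle over an ergodic probability measure preserving action of $\bZ^k$, with $A(n,\cdot)^{\pm1}$ bounded for each $n$. Then there are linear functionals $\chi_1,\ldots,\chi_d$ on $\bR^k$ such that for almost every $z$,
\[
\log\|A(n,z)^{\pm1}\|=\max_j(\pm\chi_j(n))+o(|n|)\quad\text{as }|n|\to\infty.
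\]
\end{thm}

\begin{thm}[{Invariance principle; \cite[Theorem B]{AV}, see also~\cite{BDZ}}]\label{thm:av}
Let $f$ be an automorphism of a standard probability space $(B,\cB,\mu)$, and let $N$ be a closed Riemannian manifold. Let $\Phi(b,y)=(f(b),\Phi_b(y))$ be a measurable map of $B\times N$, where $\Phi_b\in\Diff^1(N)$ and the derivatives of the maps $\Phi_b^{\pm1}$ are uniformly bounded. Let $m$ be a $\Phi$--invariant probability measure projecting to $\mu$, whose Lyapunov exponents along $N$ vanish almost everywhere.

Suppose that $\cB_0\subseteq\cB$ is a $\sigma$--algebra whose iterates generate $\cB$, that $f^{-1}\cB_0\subseteq\cB_0$, and that $b\mapsto\Phi_b$ is $\cB_0$--measurable. Then the disintegration $b\mapsto m_b$ is $\cB_0$--measurable modulo null sets.
\end{thm}

Finally, we fix notation for frames when $M$ is closed. Embed $M$ smoothly in some $\bR^D$, and let $\Pi_x$ be the orthogonal projection onto $T_xM$. A frame is a pair $p=(x,e)$, where $e\colon\bR^d\to T_xM$ is a linear isomorphism, and $hp=(hx,D_xh\circ e)$. Thus $\Fr(M)$ lies in the vector space $E=\bR^D\times\Hom(\bR^d,\bR^D)$. Put $e^+=e^{-1}\Pi_x$. The position of a second frame $q=(y,e')$ relative to $p$ is recorded by
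\[
v(p,q)=e^+(y-x),\qquad A(p,q)=e^+e'.
\]
For fixed $h\in\Diff^1(M)$, the following hold as $|x-y|\to0$, uniformly for $p$ in a compact subset of $\Fr(M)$:
\begin{align}
y-x&=e\,v(p,q)+o(|x-y|),\label{eq:a}\\
v(hp,hq)&=v(p,q)+o(|x-y|),\label{eq:b}\\
A(hp,hq)&=A(p,q)+o(1)\|e'\|.\label{eq:c}
\end{align}
The first two are first order Taylor expansions. The third holds because the operator $(D_xh)^{-1}\Pi_{hx}D_yh\,\Pi_y-\Pi_x\Pi_y$ is continuous in $(x,y)$ and vanishes on the diagonal.

\section{Proving the main result}

The manifold $M$ is closed until the last paragraph of this section.

\subsection{Invariant measures from commutation}

\begin{proof}[Proof of Proposition~\ref{prop:flags}]
Let $S_i$ be a nonempty finite generating set of $G_i$. Give $\Omega=\prod_iS_i^{\bZ}$ the product $\bP$ of the uniform measures, and let $\sigma_i$ be the left shift of the $i$--th sequence $\omega_i$. We write $\omega_i^+$ and $\omega_i^-$ for the coordinates of $\omega_i$ with nonnegative and negative index respectively, and $\omega^\pm=(\omega_i^\pm)_i$. Put $Y=\Fl(M)$. Since the factors commute, so do the homeomorphisms
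\[
T_i(\omega,y)=(\sigma_i\omega,\ \omega_i(0)y)
\]
of $\Omega\times Y$. They generate a $\bZ^k$--action $T^n(\omega,y)=(\sigma^n\omega,g(n,\omega)y)$. The $i$--th component of $g(n,\omega)$ depends only on $\omega_i^+$ if $n_i\ge0$, and only on $\omega_i^-$ if $n_i\le0$.

\smallskip\noindent\emph{Step 1: an ergodic measure.}
Consider the probability measures on $\Omega\times Y$ that project to $\bP$ and make $\omega^+$ independent of $(\omega^-,y)$. They form a nonempty compact convex set, which each $T_i$ maps into itself. By the Markov--Kakutani theorem, it contains $\bZ^k$--invariant measures. Let $m$ be an extreme point among these.

We check that $m$ is ergodic. If a continuous function $\varphi$ depends only on $y$ and finitely many coordinates of $\omega$, then $\varphi\circ T^{-(N,\ldots,N)}$ depends only on $(\omega^-,y)$ for large $N$. Such functions $\varphi$ are dense in $L^1(m)$, so every invariant set is $(\omega^-,y)$--measurable modulo null sets. Conditioning $m$ on an invariant set of positive measure therefore preserves the independence. It also preserves the projection $\bP$, since $\bP$ is ergodic. By extremality, the set has full measure.

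The fiber measures $m_\omega$ on $Y$ depend only on $\omega^-$, and almost surely
\begin{equation}\label{eq:equiv}
m_{\sigma_i\omega}=\omega_i(0)_*m_\omega.
\end{equation}

\smallskip\noindent\emph{Step 2: a direction without growth.}
Fix a Borel orthonormal trivialization of $TM$. Apply Theorem~\ref{thm:oseledets} to the cocycle $D_xg(n,\omega)$, where $x$ is the base point of $y$, and set
\[
Z=\bigcap_{j=1}^d\ker\chi_j,\qquad I=\{i\mid t_i\ne0\text{ for some }t\in Z\}.
\]
Then $|I|\ge\dim Z\ge k-d$. It suffices to prove, for each $i\in I$, that almost every $m_\omega$ is $G_i$--invariant.

Fix $i\in I$, and choose $t\in Z$ with $t_i>0$. Equip $B=[0,1)^k\times\Omega$ with $\mathrm{Leb}\times\bP$, and define
\[
f(\theta,\omega)=(\theta+t-\lfloor\theta+t\rfloor,\ \sigma^{\lfloor\theta+t\rfloor}\omega),\qquad
\Phi_{(\theta,\omega)}=g(\lfloor\theta+t\rfloor,\omega).
\]
Integer parts are taken coordinatewise. The resulting skew product on $B\times Y$ preserves $\mathrm{Leb}\times m$. Its $N$--th iterate acts on the fiber by $g_N=g(\lfloor\theta+Nt\rfloor,\omega)$. Each $\chi_j(\lfloor\theta+Nt\rfloor)$ is bounded in $N$, so almost surely
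\begin{equation}\label{eq:zero}
\log\|(D_xg_N)^{\pm1}\|=o(N).
\end{equation}

\smallskip\noindent\emph{Step 3: invariance.}
Let $\cB_0$ be generated by $\theta$, by the $\omega_j^+$ with $t_j\ge0$, and by the $\omega_j^-$ with $t_j\le0$. The integer $\lfloor\theta_j+t_j\rfloor$ is nonnegative when $t_j\ge0$, and nonpositive when $t_j\le0$. Hence $f^{-1}\cB_0\subseteq\cB_0$, and $b\mapsto\Phi_b$ is $\cB_0$--measurable. Every coordinate of $\omega$ is $f^N\cB_0$--measurable for large $N$, so $\cB_0$ is generating.

We apply Theorem~\ref{thm:av} twice. First take the base $B$ and the fiber $M$. By~\eqref{eq:zero}, the projection $\bar m_\omega$ of $m_\omega$ to $M$ is $\cB_0$--measurable.

Next take as base the skew product on $B\times M$, with the generating $\sigma$--algebra $\cB_0\otimes\mathrm{Borel}(M)$. The fiber is now the flag manifold of $\bR^d$, on which the matrices $D_x\Phi_b$ act. A matrix $A$ acts on this manifold with derivative of norm $O(\|A\|\|A^{-1}\|)$, so the exponents again vanish by~\eqref{eq:zero}. Thus the conditional measures $m_{\omega,x}$ are $\cB_0\otimes\mathrm{Borel}(M)$--measurable. It follows that
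\[m_\omega=\int m_{\omega,x}\,d\bar m_\omega(x)\]
is $\cB_0$--measurable modulo null sets.

As $t_i>0$, we conclude that $m_\omega$ does not depend on $\omega_i^-$. It does not depend on $\omega_i^+$ either. Since $\bP$ is a product measure, $m_\omega$ agrees almost everywhere with a function of $(\omega_j)_{j\ne i}$. Now~\eqref{eq:equiv} reads $m_\omega=\omega_i(0)_*m_\omega$, where $\omega_i(0)$ is uniform on $S_i$ and independent of $m_\omega$. So almost every $m_\omega$ is preserved by all of $S_i$.
\end{proof}

\subsection{Compact models}
Let $H$ be a Kazhdan group acting on $M$ by $C^1$ diffeomorphisms, and write $X=\Fr(M)$. A \emph{compact model} for $H$ consists of a compact metrizable group $K$, a homomorphism $\iota\colon H\to K$ with dense image, and a Borel map $p\colon K\to X$ such that
\[p(\iota(h)z)=h\,p(z)\]
for all $h\in H$ and Haar almost every $z\in K$.

\begin{lem}\label{lem:model}
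If $H$ preserves a Borel probability measure on $\Fl(M)$, then it has a compact model.
\end{lem}

The passage from flags to frames below is also used in~\cite{LM}. The rest of the proof adapts the argument of~\cite{Z91} to a possibly singular measure on $X$.

\begin{proof}
Take an ergodic invariant measure on $\Fl(M)$, and a Borel choice of a frame adapted to each flag. In these frames the derivative cocycle is upper triangular. By Theorem~\ref{thm:zimmer}, we can change the frames so that it takes values in a compact group. Multiplying the frame of a random flag by an independent Haar random element of this group gives an invariant probability measure on $X$. Let $\eta$ be an ergodic component of it.

Let $\mathcal H\subseteq L^2(\eta)$ be the closed span of the finite dimensional invariant subspaces. By Theorem~\ref{thm:mackey}, it suffices to show that each $\varphi\in C_c(X)$ lies in the $L^1$--closure of $\mathcal H$.

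Choose $\epsilon_0>0$ so that whenever $|x-y|\le\epsilon_0$, we have $|\Pi_x\zeta|\ge|\zeta|/2$ for $\zeta=y-x$ and for all $\zeta\in T_yM$. Fix $0<\delta<1$. For $r>0$ and frames $p=(x,e)$, $q=(y,e')$, put
\[
w_r(p,q)=\max\left\{0,\ 1-\frac{|v(p,q)|}r-\frac{\|A(p,q)-1\|}\delta\right\}
\]
if $|x-y|\le\epsilon_0$, and $w_r(p,q)=0$ otherwise. Note that
\begin{equation}\label{eq:support}
w_r(p,q)>0\quad\Longrightarrow\quad |x-y|\le2\|e\|r\ \text{ and }\ \|e'\|\le4\|e\|.
\end{equation}
For $p$ in the support of $\eta$, define
\[\kappa_r(p,q)=w_r(p,q)\Big/\int w_r(p,q')\,d\eta(q').\]

We claim that $\|\kappa_r\circ h-\kappa_r\|_{L^1(\eta\times\eta)}\to0$ as $r\to0$, for each $h\in H$ acting diagonally. Let $B_r(p,R)$ be the ball of radius $R$ about $p$ in $X$ for the norm $\max\{|x|/r,\|e\|\}$ on $E$. Given a compact set $Q\subseteq X$, there is an $R$ such that the following hold for all small $r$ and all $p\in Q$:
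\begin{enumerate}
\item[(i)] $w_r(p,\cdot)\ge1/2$ on $B_r(p,1/R)$;
\item[(ii)] $w_r(p,\cdot)$ and $w_r(hp,h\,\cdot)$ vanish outside $B_r(p,R)$;
\item[(iii)] $|w_r(hp,hq)-w_r(p,q)|\le\epsilon(r)$ for all $q$, where $\epsilon(r)\to0$.
\end{enumerate}
Indeed, (i) follows from $A(p,q)-1=e^+(e'-e)$. For (ii), apply~\eqref{eq:support} on $Q$ and on $hQ$, and use that $h^{-1}$ has bounded derivative. Then (iii) follows from (ii), \eqref{eq:b} and~\eqref{eq:c}.

Nonzero vectors in a normed space satisfy $\bigl\|a/\|a\|-b/\|b\|\bigr\|\le2\|a-b\|/\|a\|$. Since $\eta$ is invariant, for almost every $p\in Q$ we get
\[
\int|\kappa_r(hp,hq)-\kappa_r(p,q)|\,d\eta(q)\le4\epsilon(r)\,\frac{\eta(B_r(p,R))}{\eta(B_r(p,1/R))}.
\]
By Fubini's theorem, the integral of the last ratio over $X$ equals
\[
\int_X\int_{B_r(q,R)}\frac{d\eta(p)}{\eta(B_r(p,1/R))}\,d\eta(q).
\]
For any norm on $E$, a ball of radius $R$ is covered by $C(R,\dim E)$ sets of diameter less than $1/R$. Each such set contributes at most one to the inner integral. Therefore
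\[\limsup_{r\to0}\|\kappa_r\circ h-\kappa_r\|_1\le2\eta(X\setminus Q),\]
and the claim follows by enlarging $Q$.

The unit vectors $\sqrt{\kappa_r}\in L^2(\eta\times\eta)$ are thus almost invariant. By~\eqref{eq:gap}, their distance to the invariant vectors tends to zero. Squaring and truncating these invariant vectors, we obtain bounded invariant kernels $\kappa_r'$ with $\|\kappa_r'-\kappa_r\|_1\to0$. Let $U_r$ and $U_r'$ be the integral operators with kernels $\kappa_r$ and $\kappa_r'$. The operator $U_r'$ is compact on $L^2(\eta)$ and commutes with $H$, so its range lies in $\mathcal H$. Also $\|U_r\varphi-U'_r\varphi\|_1\to0$. Finally, \eqref{eq:support} and the definition of $w_r$ give, for almost every $p=(x,e)$,
\[
\limsup_{r\to0}|U_r\varphi(p)-\varphi(p)|\le\sup_{\|A-1\|\le\delta}|\varphi(x,eA)-\varphi(x,e)|.
\]
The integral of the right side therefore bounds the $L^1$--distance from $\varphi$ to $\mathcal H$. This integral tends to zero with $\delta$.
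\end{proof}

Fix a compact model, and write $p(z)=(x(z),e(z))$. The left action of $H$ on $K$ is ergodic and commutes with right translations. The map $u\mapsto p(\,\cdot\,u)$ is continuous for convergence in measure, so
\[
L=\{u\in K\mid x(zu)=x(z)\text{ for almost every }z\}
\]
is a closed subgroup. Ergodicity has two consequences. If $u\notin L$, then $x(zu)\ne x(z)$ almost everywhere. If $u\in L$, then $e(zu)=e(z)\rho(u)$ almost everywhere, for a constant matrix $\rho(u)$. The map $\rho\colon L\to\GL_d(\bR)$ is a continuous homomorphism, and its kernel consists of those $u$ with $p(\,\cdot\,u)=p$ almost everywhere.

The next lemma says that a small right translation moves most points by nearly the same vector, when this vector is read in the frames $e(z)$.

\begin{lem}\label{lem:V}
There is a function $V\colon K\to\bR^d$ with $V(u)\to0$ as $u\to1$, which vanishes on $L$ and at no other point near $1$, and which has the following properties.
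\begin{enumerate}
\item As $u\to1$, we have $x(zu)-x(z)=e(z)V(u)+o(|V(u)|)$ in measure.
\item As $u,u'\to1$, we have $V(uu')=V(u)+V(u')+o(|V(u)|+|V(u')|)$.
\item For each $l\in L$, we have $\rho(l)V(u)=V(u)+o(|V(u)|)$ as $u\to1$ in the centralizer of $l$.
\end{enumerate}
\end{lem}

In (1), the error term is $|V(u)|$ times a function of $z$ that tends to zero in measure.

\begin{proof}
Set $V=0$ on $L$. For $u\notin L$, put $v_u(z)=v(p(z),p(zu))$, and let $u\to1$. Then $x(zu)-x(z)$ is nonzero almost everywhere and tends to zero in measure. By~\eqref{eq:a} and~\eqref{eq:b}, the measure of $\{v_u=0\}$ tends to zero, and for each $h\in H$ we have
\[|v_u(\iota(h)z)-v_u(z)|/|v_u(z)|\longrightarrow0\quad\text{in measure}.\]
Let $\phi_u$ be either $\log|v_u|$ or a coordinate of $v_u/|v_u|$, extended by zero where $v_u=0$. Then $\phi_u(\iota(h)z)-\phi_u(z)\to0$ in measure.

Let $c$ be a median of $\phi_u$. The two functions $\min\{1,\max\{0,\pm(\phi_u-c)\}\}$ are almost invariant in $L^2(K)$. By~\eqref{eq:gap} and ergodicity, their distance to the constants tends to zero. Each vanishes on a set of measure at least $1/2$, so each tends to zero. Thus $\phi_u-c\to0$ in measure.

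Let $c_0$ be the median chosen for $\log|v_u|$, and let $c_1,\ldots,c_d$ be those for the coordinates. Define $V(u)=\exp(c_0)(c_1,\ldots,c_d)$. Then $V(u)\neq0$ for $u$ near $1$, and $v_u=V(u)+o(|V(u)|)$ in measure. In particular $V(u)\to0$, and (1) follows from~\eqref{eq:a}.

For (2), apply (1) to the three differences in
\[
x(zuu')-x(z)=\bigl(x(zuu')-x(zu)\bigr)+\bigl(x(zu)-x(z)\bigr).
\]
Haar measure is right invariant, and $e(zu)\to e(z)$ in measure. As $e(z)$ is injective, we obtain
\[V(uu')-V(u)-V(u')=o(|V(u)|+|V(u')|+|V(uu')|),\]
and the last term can be absorbed into the others.

For (3), note that $x(zlu)-x(zl)=x(zul)-x(zl)=x(zu)-x(z)$ almost everywhere. Apply (1) to both ends, and use $e(zl)=e(z)\rho(l)$.
\end{proof}

To count simple factors we need a special case of a theorem of L.~N.~Mann~\cite{Mann}, for which we include a proof.

\begin{lem}\label{lem:mann}
Let $K$ be a compact connected semisimple Lie group with $s$ simple factors, each of rank at least two. If $K$ acts transitively on a manifold $N$ and no simple factor acts trivially, then $\dim N\ge4s$.
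\end{lem}

\begin{proof}
We use induction on $s$, the case $s=0$ being trivial. Let $S$ be a simple factor. Its orbits are permuted transitively by $K$. Let $O$ be one of them, of dimension $c$. Since $S$ acts on $O$ with finite kernel and preserves a Riemannian metric, we have $8\le\dim S\le c(c+1)/2$. Hence $c\ge4$.

Let $S'$ be the product of the other simple factors that act trivially on the homogeneous space $S\backslash N$, and let $j$ be their number. The group $S'$ preserves $O$ and commutes with $S$, so the stabilizer in $S'$ of a point of $O$ fixes $O$ pointwise. This stabilizer is therefore normal in $S'$, and hence in $K$. It then acts trivially on $N$, so it is finite. Thus $c\ge\dim S'\ge8j$.

In all cases $c\ge4(j+1)$. The remaining $s-j-1$ factors act transitively on $S\backslash N$, and induction gives $\dim N-c\ge4(s-j-1)$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:lie}]
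Take a compact model from Lemma~\ref{lem:model}. By Fubini's theorem, dividing $K$ by a closed normal subgroup contained in $\ker\rho$ gives another compact model.

\smallskip\noindent\emph{Step 1: reduction to a Lie group.}
By Lemma~\ref{lem:V}, there is a neighborhood $U$ of $1$ on which $V$ is bounded, vanishes only on $L$, and satisfies $|V(u^2)|\ge\frac32|V(u)|$. Shrink $U$ so that $\rho(U\cap L)$ contains no nontrivial subgroup of $\GL_d(\bR)$. Repeated squaring shows that $V$ vanishes on every subgroup contained in $U$. Such a subgroup lies in $L$, and hence in $\ker\rho$. By the Peter--Weyl theorem, $U$ contains a closed normal subgroup whose quotient is a Lie group. So we may assume that $K$ is a Lie group.

Replace $K$ by its identity component, and $H$ by the preimage $H_0$ of that component. Then divide by the largest normal subgroup contained in $\ker\rho$. We now have a compact model for $H_0$ in which $K$ is a connected Lie group and $\ker\rho$ contains no nontrivial normal subgroup of $K$. From here on, $L$, $\rho$ and $V$ refer to this model.

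The countable group $\ker\iota$ fixes $p(z)$ for almost every $z$. Since $H_0$ has finite abelianization, $K$ is semisimple. By Theorem~\ref{thm:zimmer}, $K$ does not surject onto $\SO(3)$, so all its simple factors have rank at least two. It remains to count them.

\smallskip\noindent\emph{Step 2: the factors inside $L$.}
Write $K=K'K''$, where $K'$ is the product of the $s'$ simple factors contained in $L$, and $K''$ is the product of the other $s''$ factors. The group $K'\cap\ker\rho$ is normal in $K$, and hence trivial. Let $W\subseteq\bR^d$ be the fixed space of $\rho(K')$. Then $K'$ acts faithfully on an invariant complement of $W$. As $K'$ contains a torus of dimension $2s'$, we have
\begin{equation}\label{eq:inside}
4s'\le d-\dim W.
\end{equation}

\smallskip\noindent\emph{Step 3: the other factors.}
In the Lie algebra of $K''$, choose a linear complement $\mathfrak m$ to the Lie algebra of $K''\cap L$. Lemma~\ref{lem:mann}, applied to $K''/(K''\cap L)$, gives $\dim\mathfrak m\ge4s''$. In view of~\eqref{eq:inside}, it suffices to prove that $\dim\mathfrak m\le\dim W$.

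Choose a compact set $Q\subseteq X$ such that $p^{-1}(Q)$ has positive measure. For $u\notin L$, put
\[
\Theta(u)=\int_{p^{-1}(Q)}e(z)^+\,\frac{x(zu)-x(z)}{|x(zu)-x(z)|}\,dz.
\]
By bounded convergence, $\Theta$ is continuous on $K\setminus L$. Write $\hat V=V/|V|$, and let $u\to1$ in $K''\setminus L$. The three parts of Lemma~\ref{lem:V} give, in order,
\[
\Theta(u)=c(u)\hat V(u)+o(1),\quad \hat V(u^{-1})=-\hat V(u)+o(1),\quad \operatorname{dist}(\hat V(u),W)\to0.
\]
Here $c(u)=\int_{p^{-1}(Q)}|e(z)\hat V(u)|^{-1}dz$ lies between two positive constants. So the orthogonal projection of $\Theta(u)-\Theta(u^{-1})$ to $W$ is nonzero when $u$ is close to $1$.

For small nonzero $\xi\in\mathfrak m$, we have $\exp\xi\in K''\setminus L$. Taking $u=\exp\xi$ thus yields a continuous odd map from a small sphere in $\mathfrak m$ to $W\setminus\{0\}$. The Borsuk--Ulam theorem gives $\dim\mathfrak m\le\dim W$.
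\end{proof}

\subsection{Conclusion}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Suppose first that $M$ is closed. Take $I$ from Proposition~\ref{prop:flags}, and apply Proposition~\ref{prop:lie} to $H=\prod_{i\in I}G_i$. For $i\in I$, let $K_i$ be the closure of $\iota(G_i\cap H_0)$. These are pairwise commuting closed normal subgroups of $K$. Each infinite one contains a simple factor of $K$, and no two contain the same factor. Hence at most $\lfloor d/4\rfloor$ of them are infinite.

If $K_i$ is finite, then $G_i\cap\ker\iota$ has finite index in $G_i$ and fixes a frame. By Theorem~\ref{thm:thurston} it acts trivially, so $G_i$ has finite image. Since at most $d$ indices lie outside $I$, this proves the theorem for closed manifolds.

Now suppose that $M$ has a boundary component $N$. After passing to finite index subgroups, we may assume that each $G_i$ preserves $N$. Either $N$ is a point or the closed case applies to it. Thus, with at most $d+\lfloor d/4\rfloor$ exceptions, each $G_i$ has a finite index subgroup that fixes $N$ pointwise. The derivatives of this subgroup at a point of $N$ fix a hyperplane pointwise. They form a solvable group, which is finite by property~(T). A further finite index subgroup therefore fixes a frame, and it acts trivially by Theorem~\ref{thm:thurston}.
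\end{proof}

\end{document}
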